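\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage, times}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}

\newcommand{\bits}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\adeg}{\widetilde{\operatorname{deg}}}

\title{The Quantum Query Complexity of Linear-Size AC$^0$ at Every Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum query complexity of a Boolean function is the number of superposition queries to the input that are needed to compute it with bounded error. Bun, Kothari, and Thaler showed that a circuit with $n$ inputs, $s$ gates, and constant depth $d \ge 2$ can be evaluated with $\tilde{O}(\min\{n,\, n^{1/2} s^{1/2 - 2^{-d}}\})$ queries. We prove that this bound is optimal up to a factor $n^{o(1)}$, for every $d$ and every $s$.

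In particular, linear-size circuits of depth $d$ can require $n^{1-2^{-d}-o(1)}$ queries. For $d=2$, this establishes the conjectured exponent $3/4$ for linear-size DNFs, where Childs, Kimmel, and Kothari (ESA 2012) had proved $5/9$. The main ingredient is a closure operation on sparse set systems that is stable under adding one element. We use it to build a negative-weight adversary for DNFs with nearly quadratically many terms.

We also obtain:
\begin{itemize}
\item The exponent of the size at which depth-$d$ circuits begin to require $\Omega(n)$ queries. It equals $1 + 1/(2^{d-1}-1)$.
\item A lower bound at depth two that matches, up to $n^{o(1)}$, the optimal algorithm for read-many formulas of arbitrary depth.
\item The quantum query complexity of a random DNF, up to $n^{o(1)}$. It can be almost quadratically larger than the approximate degree.
\end{itemize}
\end{abstract}

\section{Introduction}

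The bounded-error quantum query complexity of $f \colon \bits^n \to \bits$, written $Q(f)$, is the least number of queries with which a quantum algorithm computes $f(x)$ with probability at least $2/3$ on every input $x$. The algorithm knows $f$, and pays only for access to $x$. Since it may read the whole input, $Q(f) \le n$.

A basic question is which functions with simple descriptions admit a quantum speedup. Grover's algorithm \cite{grover} evaluates a single $\AND$ or $\OR$ gate with $O(\sqrt{n})$ queries, and $O(\sqrt{n})$ queries suffice for every read-once formula \cite{reichardt}. Once inputs are shared between gates, the answer depends on the size and depth of the circuit.\footnote{Circuits consist of $\AND$ and $\OR$ gates of unbounded fan-in, and read variables and their negations. Size is the number of gates. Logarithms are in base $2$, and $\tilde{O}$ and $\tilde{\Omega}$ hide factors polylogarithmic in $n$.} There are depth-three circuits of nearly quadratic size that require $\tilde{\Omega}(n)$ queries \cite{beame}. On the other hand, Bun, Kothari, and Thaler \cite{bkt} proved that every linear-size circuit of constant depth $d$ can be evaluated with $\tilde{O}(n^{1-2^{-d}})$ queries. To our knowledge, this exponent has not been shown to be tight for any $d \ge 2$. The following problem was raised for $d=2$ by Childs, Kimmel, and Kothari \cite{ckk}, and for all depths in \cite{bkt}.

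\begin{problem} \label{prob:main}
How many quantum queries are needed to evaluate linear-size circuits of depth $d$? In particular, do linear-size DNFs require about $n^{3/4}$ queries?
\end{problem}

Bun, Kothari, and Thaler conjectured that some linear-size DNF requires $\Omega(n^{3/4})$ queries. We determine the exponent in Problem~\ref{prob:main} at every depth: it is $1-2^{-d}$. The same argument gives the exponent for every circuit size. Our lower bound for linear size loses a factor $2^{O(\sqrt{\log n \log\log n})}$, so we prove the conjecture up to this factor and not in its literal form. The hard circuits are obtained by the probabilistic method.

\medskip \noindent \textbf{Applications.}
Section~\ref{sec:apps} contains two further consequences.
\begin{itemize}
\item A formula with $n$ variables, $S$ leaves, and $G$ gates can be evaluated with $O(\min\{n, \sqrt{S}, n^{1/2}G^{1/4}\})$ queries. This is nearly optimal at each depth $d \ge 3$, and depth two was left open \cite{ckk}. We show that it is optimal up to $n^{o(1)}$ at depth two as well.
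\item A random DNF with $n^2$ terms of logarithmic width requires $n^{1-o(1)}$ queries, although its approximate degree is $O(\sqrt{n \log n})$.
\end{itemize}

\subsection{Prior Work on Evaluating Circuits}

\subsubsection{Lower Bounds via Composition}
Quantum query complexity is multiplicative under composition on disjoint sets of variables \cite{hls, reichardt}. Childs, Kimmel, and Kothari \cite{ckk} used this to turn hard functions with polynomial-size circuits into moderately hard functions with linear-size circuits. Starting from Element Distinctness, they obtained a linear-size DNF that requires $\tilde{\Omega}(n^{5/9})$ queries. Starting from the depth-three function of Beame and Machmouchi \cite{beame}, they obtained the bound $n^{1-2^{-\Omega(d)}}$ at depth $d$.

As pointed out in \cite{bkt}, the same composition argument would resolve Problem~\ref{prob:main} given one missing function: a DNF of \emph{quadratic} size with linear query complexity. The size matters. Sherstov \cite{sherstov} constructed, for every $\delta>0$, a DNF of size $n^{O_\delta(1)}$ with approximate degree $\Omega(n^{1-\delta})$, and hence with at least that query complexity. But padding a DNF of size $n^{A}$ down to linear size gives the exponent at most $1/2 + 1/(2A)$.

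\subsubsection{The Adversary Method and Certificate Structures}
For a DNF of width $w$, the adversary method with nonnegative weights cannot prove a bound above $O(\sqrt{nw})$ \cite{zhang, spalekszegedy}. H{\o}yer, Lee, and \v{S}palek \cite{hls} showed that negative weights are also allowed, and these are not subject to the barrier.

Belovs and \v{S}palek \cite{belovsspalek} constructed negative-weight adversaries for the $k$-sum problem. Belovs and Rosmanis \cite{belovsrosmanis} generalized the construction to families of certificates, using dual solutions of the learning graph program. Our adversary matrix has the form introduced in these two papers. Their hard functions place an orthogonal array on each certificate, over an alphabet at least as large as the number of certificates. Writing out such arrays as DNF terms increases the size by a large polynomial, which we cannot afford.

\subsubsection{Additional Prior Work}
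The closest recent work is by Gilani and Zhou \cite{gilanizhou}, who use compressed oracles to prove lower bounds for finding an all-ones certificate from a known family. Their analysis counts the certificates that one query can push across a threshold. For every $\delta>0$, their bound for clique collision gives a DNF with $O(n^2)$ terms that requires $\Omega(n^{2/3-\delta})$ queries. Padding as in \cite{ckk} then gives exponents approaching $7/12$ for linear size.

One motivation for Problem~\ref{prob:main} in \cite{ckk} was Boolean matrix product verification. The bounds for that problem have recently been improved \cite{glz}, and we make no claim about it.

\subsection{Our Results and Techniques}

Set $\ell(n) = \sqrt{\log n \cdot \log\log n}$ for $n \ge 4$, and $\ell(n)=1$ for $n<4$. Note that $2^{O(\ell(n))} = n^{o(1)}$. Implied constants may depend on $d$ and $\eps$.

\begin{theorem} \label{thm:main}
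Fix $d \ge 2$. For all $n, s \ge 1$, there is a monotone circuit on $n$ variables, of depth at most $d$ and size at most $s$, whose quantum query complexity is at least
\[ \min\{n,\ n^{1/2} s^{1/2-2^{-d}}\} \cdot 2^{-O(\ell(n))}. \]
\end{theorem}

This matches the algorithm of \cite{bkt} (see Proposition~\ref{prop:upper}). For example, the exponents for linear size at depths $2$, $3$, and $4$ are $3/4$, $7/8$, and $15/16$. With slightly more gates, the subpolynomial loss disappears.

\begin{theorem} \label{thm:linear}
Fix $d \ge 2$ and $\eps>0$. For all $n$, there is a monotone circuit on $n$ variables, of depth at most $d$ and size $O(n^{1+1/(2^{d-1}-1)+\eps})$, whose quantum query complexity is $\Omega(n)$.
\end{theorem}

By Proposition~\ref{prop:upper}, circuits of size $n^{1+1/(2^{d-1}-1)-\eps}$ can be evaluated with $n^{1-\Omega(1)}$ queries. The thresholds at depths $2$, $3$, and $4$ are therefore $n^2$, $n^{4/3}$, and $n^{8/7}$. The case $d=2$ also gives a polynomial-size DNF of the kind requested in \cite[Open Problem 1]{bkt}, though our concern here is the exponent of the size.

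Both theorems follow from a statement about DNFs.

\begin{theorem} \label{thm:dnf} \mbox{}
\begin{enumerate}
\item[(a)] Let $n \le m \le n^3$ and $w = \lceil \log m \rceil + 1$. Choose $w$-element sets $V_1, \dots, V_m \subseteq [n]$ independently and uniformly. With probability $1-o(1)$, every DNF $f$ whose $c$th term has variable set $V_c$, with any choice of negations, satisfies
\[ Q(f) \ge \min\{n, \sqrt{m}\} \cdot 2^{-O(\ell(n))}. \]
\item[(b)] Fix $\eps>0$. For all sufficiently large $n$, there is a DNF $f$ on $n$ variables with at most $n^{2+\eps}$ terms and $Q(f) = \Omega(n)$.
\end{enumerate}
\end{theorem}

\subsubsection{The Construction}
An $\OR$ of $m$ terms on disjoint variables requires $\Omega(\sqrt{m})$ queries. We want to retain this bound while packing $m \approx n^2$ terms into only $n$ variables, so that each variable appears in about $n$ terms. We choose the variable sets at random. Such a family is \emph{sparse}: for a suitable threshold $t$, any set $Y$ of somewhat fewer than $n$ variables contains more than $t$ variables from at most $|Y|$ of the terms. Reusing variables along an expanding set system is a familiar device in proof complexity \cite{abrw, razborov}.

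A few variables of a term do reveal something about whether it is satisfied. In part (a) we bound this effect, at the cost of a subpolynomial factor. In part (b) we remove it, by replacing each term with a disjunction of $n^{O(\eps)}$ terms that form a binary orthogonal array.

\subsubsection{The Analysis}
We describe the argument informally. The adversary matrices of \cite{belovsspalek, belovsrosmanis} are specified by numbers $\alpha_c(S)$, one for each term $c$ and set of variables $S$. Think of $S$ as the variables the algorithm has read, and of $\alpha_c(S)$ as the extent to which term $c$ is still unexamined. We need $\alpha_c(\emptyset) = 1$, and $\alpha_c(S) = 0$ whenever $|S \cap V_c| > t$. The lower bound is roughly $\sqrt{m/L}$, where
\begin{equation} \label{eq:intro}
L = \max_{S, j} \sum_{c=1}^m \big(\alpha_c(S) - \alpha_c(S \cup \{j\})\big)^2.
\end{equation}

A first attempt is to let $\alpha_c(S)$ decrease linearly to zero as $|S|$ grows to $T$, and to drop it to zero as soon as $|S \cap V_c| > t$. The linear decrease contributes $m/T^2$ to \eqref{eq:intro}, which is acceptable. The drop is not. A set of size about $T$ can hold exactly $t$ variables from each of about $T/t$ terms that share one further variable $j$. Adding $j$ sends all these terms across the threshold at once. The best choice of $T$ then gives only about $m^{1/3} = n^{2/3}$.

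In this example, the variable $j$ should have been regarded as read before it was queried. We therefore apply the threshold to a \emph{closure} of $S$. The closure may buy additional variables at a price $\lambda$ each, and it earns a reward for pushing terms beyond the threshold. Sparsity keeps the closure small.

For a fixed price, adding one element to $S$ may still enlarge the closure enormously. Our main observation is that this cannot happen for most prices. The size of the closure is minus the derivative in $\lambda$ of the optimal profit, and forcing one more element into the closure changes that profit by at most $\lambda$. Integrating over a range of prices shows that one new element enlarges the closure by at most \emph{two} variables on average. With a random price, the threshold contributes only $O(\log n)$ to \eqref{eq:intro}.

\subsection{Paper Organization}
Section~\ref{sec:prelims} states the results we use from the literature. Section~\ref{sec:reduction} derives Theorems~\ref{thm:main} and~\ref{thm:linear} from Theorem~\ref{thm:dnf}, and Section~\ref{sec:analysis} proves Theorem~\ref{thm:dnf}. Section~\ref{sec:apps} gives the applications, and Section~\ref{sec:future} lists open questions.

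\section{Preliminaries} \label{sec:prelims}

We write $[n] = \{1, \dots, n\}$ and $\binom{w}{\le r} = \sum_{i \le r} \binom{w}{i}$. For $S \subseteq [n]$, let $\chi_S(x) = (-1)^{\sum_{i \in S} x_i}$. The symmetric difference of sets is denoted by $\triangle$. The norm $\|\cdot\|$ is the Euclidean norm of a vector or the spectral norm of a matrix, and $\odot$ is the entrywise product. The function $f \circ g$ applies $f$ to copies of $g$ on disjoint sets of variables. We use the fact that $Q(\AND_a) = Q(\OR_a) = \Theta(\sqrt{a})$ \cite{grover, bbbv}.

\begin{theorem}[\cite{hls, reichardt}] \label{thm:composition}
For all total Boolean functions $f$ and $g$, we have $Q(f \circ g) = \Theta(Q(f) \cdot Q(g))$, with absolute implied constants.
\end{theorem}

\subsection{The Adversary Method}
Let $\Gamma$ be a real matrix whose columns are indexed by $f^{-1}(0)$ and whose rows are labeled by elements of $f^{-1}(1)$. Let $\Delta_j$ be the $0/1$ matrix of the same shape with a $1$ wherever the row label and the column index differ in coordinate $j$.

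\begin{theorem}[H{\o}yer, Lee, and \v{S}palek \cite{hls}] \label{thm:adversary}
If $\Gamma \ne 0$, then $Q(f) = \Omega\big(\|\Gamma\| / \max_{j} \|\Gamma \odot \Delta_j\|\big)$.
\end{theorem}

As in \cite{belovsspalek}, we allow several rows to carry the same label. This reduces to the case of distinct labels as follows. Let $u$ be a top left singular vector of $\Gamma$, and let $u_x$ be obtained from $u$ by zeroing the entries with labels other than $x$. Let $U$ have one row $u_x^{\top}/\|u_x\|$ for each $x$ with $u_x \ne 0$. The rows of $U$ are orthonormal and span a space containing $u$, so $\|U\Gamma\| = \|\Gamma\|$. Moreover $(U\Gamma) \odot \Delta_j = U(\Gamma \odot \Delta_j)$, which has norm at most $\|\Gamma \odot \Delta_j\|$.

\subsection{The Upper Bound}

\begin{theorem}[{Bun, Kothari, and Thaler \cite[Theorem 1]{bkt}}] \label{thm:shared}
Let $h \colon \bits^n \to \bits$ be obtained by applying $f \colon \bits^m \to \bits$ to $m$ conjunctions of literals, which may share variables. Then $Q(h) = O(\sqrt{Q(f) \cdot n} \cdot \log^2(mn))$.
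\end{theorem}

The next bound is the recursion of \cite{bkt}, written out for arbitrary size.

\begin{proposition} \label{prop:upper}
Fix $d \ge 2$. Every circuit of depth $d$ and size $s$ on $n$ variables can be evaluated with $\tilde{O}(\min\{n,\, n^{1/2} s^{1/2-2^{-d}}\})$ quantum queries.
\end{proposition}

\begin{proof}
We may assume $s \le n^2$, since otherwise the minimum is $n$. Let $U_d(n,s)$ be the largest query complexity of a circuit with at most these parameters. For each gate that reads literals, replace those literals by one new variable equal to their $\AND$ or $\OR$, according to the type of the gate. A gate that read only literals can then be deleted. What remains has depth at most $d-1$, size at most $s$, and at most $s$ inputs. Each input is a conjunction of literals or the negation of one. Theorem~\ref{thm:shared} gives
\[ U_d(n,s) = O\Big(\sqrt{n \cdot U_{d-1}(s,s)} \cdot \log^2(2ns)\Big). \]
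Since $U_1(s,s) = O(\sqrt{s})$, induction gives $U_{d-1}(s,s) = \tilde{O}(s^{1-2^{1-d}})$, and the claim follows.
\end{proof}

\section{From Quadratic-Size DNFs to Circuits of Every Depth} \label{sec:reduction}

In this section we assume Theorem~\ref{thm:dnf}. The argument is the composition scheme of \cite{ckk}, applied to our DNFs. We first record the building blocks.

\begin{corollary} \label{cor:gadgets}
Fix $\eps>0$. For every $b \ge 1$, there are monotone DNFs $g_b$ and $h_b$ on $b$ variables with the following properties.
\begin{itemize}
\item The DNF $g_b$ has at most $b^2$ terms, width $O(\log (2b))$, and $Q(g_b) \ge b \cdot 2^{-O(\ell(b))}$.
\item The DNF $h_b$ has at most $b^{2+\eps}$ terms, and $Q(h_b) = \Omega(b)$.
\end{itemize}
\end{corollary}

\begin{proof}
For $b$ below any fixed constant, take a single variable. For larger $b$, obtain $g_b$ from Theorem~\ref{thm:dnf}(a) with $n=b$, $m=b^2$, and no negations. To obtain $h_b$, take the DNF $f$ of Theorem~\ref{thm:dnf}(b) on $\lfloor b/2 \rfloor$ variables, and replace each negated literal $\neg x_i$ by a new variable $x_i'$. An algorithm for the result computes $f$ when run with $x_i' = \neg x_i$.
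\end{proof}

If $g$ is a monotone DNF, then its dual $g^{\dagger}(x) = \neg g(\neg x)$ is a monotone CNF of the same size, and $Q(g^\dagger) = Q(g)$. Call a monotone circuit \emph{homogeneous} if all gates that read a variable have the same type.

\begin{lemma} \label{lem:merge}
Let $F$ be computed by a homogeneous circuit of depth $k$ and size $s$ on $D$ variables.
\begin{enumerate}
\item[(a)] Let $g$ be a monotone DNF with $m$ terms. Then one of $F \circ g$ and $F \circ g^{\dagger}$ has a homogeneous circuit of depth at most $k+1$ and size at most $s + Dm$.
\item[(b)] For every $a \ge 1$, one of $F \circ \AND_a$ and $F \circ \OR_a$ has a monotone circuit of depth $k$ and size $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the inner function whose top gate has the same type as the gates of $F$ that read variables. Merge each copy of that top gate into the gates it feeds. In (a), the only new gates are the $Dm$ bottom gates of the copies. They have a common type, and no other gate reads a variable. In (b), there are no new gates.
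\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:dnf}]
Let $\gamma = 1-2^{1-d}$ and $\sigma = \min\{s, n^{1/\gamma}\}$. The desired bound is $\sqrt{n \sigma^{\gamma}} \cdot 2^{-O(\ell(n))}$. If $\sigma < d$, the function $\OR_n$ suffices. Otherwise set $G = \sigma/d \ge 1$ and
\[ b_i = \lfloor G^{2^{-i}} \rfloor, \qquad i = 1, \dots, d-1. \]
Compose $g_{b_1}, \dots, g_{b_{d-1}}$ in this order, from the outside in, taking duals as required by Lemma~\ref{lem:merge}(a). The result $F$ has a homogeneous circuit of depth at most $d$. The copies of $g_{b_i}$ contribute at most
\begin{equation} \label{eq:level}
b_1 \cdots b_{i-1} \cdot b_i^2 \le G^{1-2^{1-i}} \cdot G^{2^{1-i}} = G
\end{equation}
gates, apart from the output gate. So the size is at most $1+(d-1)G \le s$.

The number of variables of $F$ is $D = b_1 \cdots b_{d-1}$, which satisfies $2^{1-d} G^{\gamma} \le D \le G^{\gamma} \le n$. Theorem~\ref{thm:composition} gives $Q(F) \ge D \cdot 2^{-O(\ell(n))}$. Now apply Lemma~\ref{lem:merge}(b) with $a = \lfloor n/D \rfloor$. This keeps the depth and size, and uses at most $n$ variables. By Theorem~\ref{thm:composition} again, the query complexity is at least
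\[ D\sqrt{a} \cdot 2^{-O(\ell(n))} \ge \sqrt{nD} \cdot 2^{-O(\ell(n))} \ge \sqrt{n\sigma^{\gamma}} \cdot 2^{-O(\ell(n))}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear} assuming Theorem~\ref{thm:dnf}]
Keep $\gamma = 1-2^{1-d}$, so that $1/\gamma = 1+1/(2^{d-1}-1)$. Set $G = n^{1/\gamma}$, define $b_i$ as above, and compose $h_{b_1}, \dots, h_{b_{d-1}}$ or their duals. The result has depth at most $d$ and $D$ variables, where $2^{1-d}n \le D \le n$. Its query complexity is $\Omega(D)$. By \eqref{eq:level} and $b_i \le n$, its size is at most $1+(d-1) G n^{\eps}$.
\end{proof}

\section{Analyzing DNFs on Sparse Set Systems} \label{sec:analysis}

We prove both parts of Theorem~\ref{thm:dnf} from one criterion. Throughout, $V_1, \dots, V_m$ are subsets of $[n]$ of size $w$, and $t \ge 1$ is an integer.

\begin{definition} \label{def:sparse}
An index $c \in [m]$ is \emph{heavy} for $Y \subseteq [n]$ if $|Y \cap V_c| > t$, and \emph{light} otherwise. The family is \emph{$(K,t)$-sparse} if every $Y$ with $|Y| \le K$ has at most $|Y|$ heavy indices.
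\end{definition}

For each $c$, fix a nonempty set $P_c \subseteq \bits^{V_c}$ of patterns. Define
\[ X_c = \{x \in \bits^n : x|_{V_c} \in P_c\}, \qquad \mu_c(S) = \E_{x \in X_c}[\chi_S(x)]. \]
Note that $\mu_c(S) = 0$ unless $S \subseteq V_c$. Let $f$ be the indicator function of $X_1 \cup \dots \cup X_m$. It is a DNF of width $w$ with $\sum_c |P_c|$ terms.

\begin{theorem} \label{thm:criterion}
Let $K \ge 4$ be an integer and let $B \ge 1$. Suppose that:
\begin{enumerate}
\item[(C1)] The family $V_1, \dots, V_m$ is $(K,t)$-sparse.
\item[(C2)] $\sum_c |P_c| \le 2^{w-1}$.
\item[(C3)] For each $c$, and all real coefficients $a_S$ that vanish whenever $|S \cap V_c| > t+1$,
\[ \E_{x \in X_c} \Big[\Big(\sum_S a_S \chi_S(x)\Big)^2\Big] \le B \sum_S a_S^2. \]
\item[(C4)] $\sum_{1 \le |S| \le t} \big(\sum_c |\mu_c(S)|\big)^2 \le m^2/16$.
\end{enumerate}
Then $Q(f) = \Omega\big(B^{-1/2} \cdot \min\{K, \sqrt{m/w}\}\big)$, with an absolute implied constant.
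\end{theorem}

Random families satisfy (C1), by a union bound that we defer to Appendix~\ref{app:sparse}.

\begin{lemma} \label{lem:sparse}
Let $n \ge 8$, $1 \le t < w \le n$, and $m \le n^3$. If $V_1, \dots, V_m$ are independent uniform $w$-element subsets of $[n]$, then with probability at least $1-8/n$ they are $(K,t)$-sparse for
\[ K = \Big\lfloor \frac{t}{e w} \cdot n^{1-5/t} \Big\rfloor. \]
\end{lemma}

Before proving the criterion, we show that it implies Theorem~\ref{thm:dnf}. In both parts we take $n$ sufficiently large.

\begin{proof}[Proof of Theorem~\ref{thm:dnf}(a) assuming Theorem~\ref{thm:criterion}]
Here each $P_c$ is a single pattern. Set
\[ t = \Big\lceil \sqrt{\log n/\log\log n} \Big\rceil, \qquad B = \binom{w}{\le t+1} \le (w+1)^{t+1} = 2^{O(\ell(n))}. \]
Since $n^{5/t} \le 2^{5\ell(n)}$, Lemma~\ref{lem:sparse} gives (C1) with $K \ge n \cdot 2^{-O(\ell(n))}$, except with probability $8/n$. Condition (C2) holds by the choice of $w$.

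For (C3), note that on $X_c$ we have $\chi_S = \pm \chi_{S \setminus V_c}$, and the variables outside $V_c$ are uniform. Grouping the sets $S$ by $U = S \setminus V_c$, the left side of (C3) becomes
\[ \sum_{U \subseteq [n] \setminus V_c} \Big( \sum_{A \subseteq V_c,\ |A| \le t+1} \pm\, a_{U \cup A} \Big)^2. \]
By Cauchy--Schwarz, this is at most $B \sum_S a_S^2$.

For (C4), we have $|\mu_c(S)| = 1$ when $S \subseteq V_c$. The left side of (C4) thus counts the triples $(c, c', S)$ with $S \subseteq V_c \cap V_{c'}$ and $1 \le |S| \le t$. This is at most $B$ times the number of ordered pairs $(c,c')$ with $V_c \cap V_{c'} \ne \emptyset$. Two independent sets intersect with probability at most $w^2/n$. As $m \ge n$, the expectation of the left side is at most
\[ B(m + m^2w^2/n) \le 2Bw^2m^2/n. \]
By Markov's inequality, (C4) fails with probability at most $32Bw^2/n = o(1)$.

Neither failure event depends on the patterns $P_c$. Theorem~\ref{thm:criterion} now gives the claim for all choices of negations.
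\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}(b) assuming Theorem~\ref{thm:criterion}]
We may assume $\eps \le 1$. Choose $\delta \in (0, 1/10)$ with $H(3\delta) \le \eps/10$, where $H$ is the binary entropy function. Set
\[ w = \lceil 4\log n \rceil, \qquad t = \lceil \delta w \rceil, \qquad m = n^2 w. \]
Then $t/w \ge \delta$ and $n^{5/t} \le 2^{5/(4\delta)}$. Lemma~\ref{lem:sparse} therefore provides a family satisfying (C1) with $K = \Omega(n)$.

Let $N = \binom{w}{\le 2t+2}$. Since $2t+2 \le 3\delta w$, we have $N \le 2^{H(3\delta)w} \le 2n^{0.4\eps}$. We choose a subspace $P \subseteq \F_2^w$ by the Gilbert--Varshamov argument. A fixed nonzero vector is orthogonal to $\lceil \log N \rceil$ independent uniform vectors with probability at most $1/N$. There are $N-1$ nonzero vectors of weight at most $2t+2$. So some subspace $P$ with $|P| \le 2N$ is orthogonal to none of them. Let each $P_c$ be a copy of $P$ on the coordinates $V_c$. Then
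\begin{equation} \label{eq:array}
\mu_c(S) = 0 \qquad \text{whenever } 1 \le |S| \le 2t+2.
\end{equation}

The number of terms is $m|P| \le 4w n^{2+0.4\eps} \le n^{2+\eps} \le 2^{w-1}$, which gives the size bound and (C2). By \eqref{eq:array}, the left side of (C4) is zero. For (C3), let $S \ne S'$ each meet $V_c$ in at most $t+1$ elements. Either $S \triangle S' \not\subseteq V_c$, or $1 \le |S \triangle S'| \le 2t+2$. In both cases $\mu_c(S \triangle S') = 0$. These characters are thus orthonormal on $X_c$, and (C3) holds with $B=1$. Since $\sqrt{m/w} = n$, Theorem~\ref{thm:criterion} gives $Q(f) = \Omega(n)$.
\end{proof}

\subsection{Organization of the Proof of Theorem~\ref{thm:criterion}}
Set $T = \lfloor K/4 \rfloor$, so that $T \ge 1$ and $T \ge K/8$. The proof has three steps.

\paragraph{Step 1.} We define a closure $\cl_\lambda(S)$ for sets of size at most $T$. For a random price $\lambda$, adding an element to $S$ creates only $O(w)$ new heavy indices in expectation.

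\paragraph{Step 2.} We average over $\lambda$ to obtain coefficients $\alpha_c(S)$ for which the quantity \eqref{eq:intro} is $O(m/T^2 + w)$.

\paragraph{Step 3.} We place these coefficients in an adversary matrix and estimate the two norms in Theorem~\ref{thm:adversary}.

\medskip
Steps 1 and 2 use only (C1).

\subsection{Step 1: A Stable Closure}

For $Y \subseteq [n]$ and $\lambda \in [2w, 4w]$, define
\[ g(Y) = \sum_{c=1}^m \max\{0,\ |Y \cap V_c| - t\}, \qquad \val_\lambda(Y) = g(Y) - \lambda |Y|. \]
Each summand of $g$ is a nondecreasing convex function of $|Y \cap V_c|$. Hence $g$ is monotone, and $\val_\lambda$ is supermodular:
\begin{equation} \label{eq:super}
\val_\lambda(Y \cup Y') + \val_\lambda(Y \cap Y') \ge \val_\lambda(Y) + \val_\lambda(Y').
\end{equation}
Only heavy indices contribute to $g$, and each contributes at most $w$. So (C1) gives
\begin{equation} \label{eq:gbound}
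g(Y) \le w|Y| \qquad \text{whenever } |Y| \le K.
\end{equation}

Let $|S| \le T$. A set $Y$ is \emph{feasible} for $S$ if $S \subseteq Y \subseteq [n]$ and $|Y| \le K$. Let $M_S(\lambda)$ be the largest value of $\val_\lambda$ on feasible sets, and call a feasible set attaining it \emph{optimal} for $S$. The next lemma adapts Topkis's lattice argument \cite{topkis} to the size constraint.

\begin{lemma} \label{lem:closure}
Fix $\lambda \in [2w,4w]$. Each $S$ with $|S| \le T$ has an optimal set $\cl_\lambda(S)$ that contains all its other optimal sets. Moreover:
\begin{enumerate}
\item[(a)] $S \subseteq \cl_\lambda(S)$ and $|\cl_\lambda(S)| \le 2|S|$. In particular, $\cl_\lambda(\emptyset) = \emptyset$.
\item[(b)] If $S \subseteq S'$ and $|S'| \le T$, then $\cl_\lambda(S) \subseteq \cl_\lambda(S')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be optimal for $S$. Since $S$ is itself feasible, \eqref{eq:gbound} gives
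\[ (w-\lambda)|Y| \ge \val_\lambda(Y) \ge \val_\lambda(S) \ge -\lambda|S|. \]
Thus $|Y| \le \lambda|S|/(\lambda-w) \le 2|S| \le K/2$.

Now let $S \subseteq S'$ with $|S'| \le T$, and let $Y'$ be optimal for $S'$. By the bound just proved, $|Y \cup Y'| \le K$, so $Y \cup Y'$ is feasible for $S'$. Also $Y \cap Y'$ is feasible for $S$, so $\val_\lambda(Y \cap Y') \le \val_\lambda(Y)$. Then \eqref{eq:super} gives $\val_\lambda(Y \cup Y') \ge \val_\lambda(Y')$. That is, $Y \cup Y'$ is optimal for $S'$.

Taking $S'=S$ shows that the optimal sets for $S$ are closed under union. This proves that $\cl_\lambda(S)$ exists, and (a) follows. In general, $\cl_\lambda(S) \cup \cl_\lambda(S')$ is optimal for $S'$ and hence contained in $\cl_\lambda(S')$. This is (b).
\end{proof}

The following proposition is the heart of the proof.

\begin{proposition} \label{prop:stable}
Let $|S| < T$, let $j \notin S$, and put $S' = S \cup \{j\}$. If $\lambda$ is uniform in $[2w,4w]$, then
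\begin{align}
& \E_\lambda\big[\, |\cl_\lambda(S')| - |\cl_\lambda(S)| \,\big] \le 2, \label{eq:stable-size} \\
& \E_\lambda\big[\, \#\{c : c \text{ is light for } \cl_\lambda(S) \text{ and heavy for } \cl_\lambda(S')\} \,\big] \le 8w. \label{eq:stable-heavy}
\end{align}
\end{proposition}

\begin{proof}
Every set feasible for $S'$ is feasible for $S$, so $M_{S'}(\lambda) \le M_S(\lambda)$. Conversely, $\cl_\lambda(S) \cup \{j\}$ has at most $2|S|+1 \le K$ elements, so it is feasible for $S'$. As $g$ is monotone, its value is at least $M_S(\lambda) - \lambda$. Writing $D(\lambda) = M_S(\lambda) - M_{S'}(\lambda)$, we have shown that
\begin{equation} \label{eq:gap}
0 \le D(\lambda) \le \lambda.
\end{equation}

The function $M_S$ is the maximum of finitely many affine functions of $\lambda$. It is therefore continuous and piecewise linear. Outside a finite set of prices, $\cl_\lambda(S)$ is locally constant and the derivative of $M_S$ equals $-|\cl_\lambda(S)|$. The same holds for $S'$. Consequently,
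\[ \int_{2w}^{4w} \big( |\cl_\lambda(S')| - |\cl_\lambda(S)| \big)\, d\lambda = D(4w) - D(2w) \le 4w, \]
where the inequality is \eqref{eq:gap}. Dividing by $2w$ proves \eqref{eq:stable-size}.

For \eqref{eq:stable-heavy}, fix $\lambda$, and write $Y = \cl_\lambda(S)$ and $Y' = \cl_\lambda(S')$. By Lemma~\ref{lem:closure}(b), $Y \subseteq Y'$. So no summand of $g$ decreases from $Y$ to $Y'$, and each newly heavy index increases its summand by at least one. The number of newly heavy indices is therefore at most
\[ g(Y') - g(Y) = \lambda(|Y'| - |Y|) - D(\lambda) \le 4w(|Y'|-|Y|). \]
Take expectations and apply \eqref{eq:stable-size}.
\end{proof}

\subsection{Step 2: The Coefficients}

\begin{proposition} \label{prop:alpha}
There are functions $\alpha_1, \dots, \alpha_m \colon 2^{[n]} \to [0,1]$ such that:
\begin{align}
& \alpha_c(\emptyset) = 1 && \text{for all } c, \label{eq:alpha-empty} \\
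& \alpha_c(S) = 0 && \text{whenever } |S \cap V_c| > t, \label{eq:alpha-heavy} \\
& \sum_{c=1}^m \big(\alpha_c(S) - \alpha_c(S \triangle \{j\})\big)^2 \le \frac{2m}{T^2} + 16w && \text{for all } S \subseteq [n] \text{ and } j \in [n]. \label{eq:alpha-lip}
\end{align}
\end{proposition}

\begin{proof}
Set $\alpha_c(S) = 0$ for $|S| > T$. For $|S| \le T$, with $\lambda$ uniform in $[2w,4w]$, set
\[ p_c(S) = \Pr_\lambda[\,c \text{ is light for } \cl_\lambda(S)\,], \qquad \alpha_c(S) = \Big(1 - \frac{|S|}{T}\Big) \cdot p_c(S). \]
Properties \eqref{eq:alpha-empty} and \eqref{eq:alpha-heavy} follow from Lemma~\ref{lem:closure}(a).

For \eqref{eq:alpha-lip}, by symmetry we may assume $j \notin S$. Let $S' = S \cup \{j\}$. If $|S| \ge T$, then every $\alpha_c$ vanishes at both $S$ and $S'$. Otherwise, put $\eta_c = p_c(S) - p_c(S')$. Lemma~\ref{lem:closure}(b) shows that $\eta_c$ is the probability that $c$ is newly heavy. Hence $0 \le \eta_c \le 1$, and $\sum_c \eta_c \le 8w$ by \eqref{eq:stable-heavy}. We have
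\[ \alpha_c(S) - \alpha_c(S') = \frac{p_c(S')}{T} + \Big(1 - \frac{|S|}{T}\Big)\eta_c \in \Big[0,\ \frac{1}{T} + \eta_c\Big]. \]
The square of this difference is at most $2/T^2 + 2\eta_c$. Summing over $c$ completes the proof.
\end{proof}

\subsection{Step 3: The Adversary Matrix}

We follow the pattern of \cite{belovsspalek, belovsrosmanis}. We define a matrix with a column for every input, and then delete the columns on which $f$ is $1$.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For $S \subseteq [n]$ and $c \in [m]$, define vectors $e_S \in \R^{\bits^n}$ and $r_{c,S} \in \R^{X_c}$ by
\[ e_S(y) = 2^{-n/2} \chi_S(y), \qquad r_{c,S}(x) = |X_c|^{-1/2} \chi_S(x). \]
The vectors $e_S$ form an orthonormal basis. Each $r_{c,S}$ is a unit vector, and $\langle r_{c,\emptyset}, r_{c,S} \rangle = \mu_c(S)$. Let $\widehat{\Gamma}$ be the matrix obtained by stacking the $m$ blocks
\[ \widehat{\Gamma}_c = \sum_{S \subseteq [n]} \alpha_c(S)\, r_{c,S}\, e_S^{\top} \]
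on top of one another. Its rows are indexed by pairs $(c,x)$ with $x \in X_c$, and we give row $(c,x)$ the label $x \in f^{-1}(1)$. Let $\Gamma$ be the submatrix formed by the columns in $f^{-1}(0)$.

\paragraph{The norm of $\Gamma$.}
Let $u$ be the concatenation of $r_{1,\emptyset}, \dots, r_{m,\emptyset}$, so that $\|u\| = \sqrt{m}$. Let $v(y) = 2^{-n/2}(1-f(y))$, and write $\hat{v}(S) = \langle e_S, v \rangle$. Then $\|v\| \le 1$. By (C2) and a union bound, $\hat{v}(\emptyset) = \Pr_y[f(y)=0] \ge 1/2$ for uniform $y$.

If $\alpha_c(S)\mu_c(S) \ne 0$, then $S \subseteq V_c$, and so $|S| \le t$ by \eqref{eq:alpha-heavy}. Therefore
\begin{align*}
u^{\top} \widehat{\Gamma} v &= \sum_c \sum_S \alpha_c(S)\, \mu_c(S)\, \hat{v}(S) \\
&\ge m \cdot \hat{v}(\emptyset) - \sum_{1 \le |S| \le t} |\hat{v}(S)| \sum_c |\mu_c(S)| && \text{by \eqref{eq:alpha-empty} and } 0 \le \alpha_c \le 1 \\
&\ge \frac{m}{2} - \|v\| \cdot \frac{m}{4} \ \ge\ \frac{m}{4} && \text{by Cauchy--Schwarz and (C4).}
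\end{align*}
The vector $v$ is supported on $f^{-1}(0)$, so the deleted columns play no part in this sum. We conclude that
\begin{equation} \label{eq:numerator}
\|\Gamma\| \ge \sqrt{m}/4.
\end{equation}

\paragraph{The norm of $\Gamma \odot \Delta_j$.}
Fix $j \in [n]$, and extend $\Delta_j$ to all columns. Its entry in row $(c,x)$ and column $y$ is $\big(1 - \chi_{\{j\}}(x)\chi_{\{j\}}(y)\big)/2$. Since $\chi_S \chi_{\{j\}} = \chi_{S \triangle \{j\}}$, block $c$ of $\widehat{\Gamma} \odot \Delta_j$ equals
\[ \sum_S \beta_c(S)\, r_{c,S}\, e_S^{\top}, \qquad \text{where } \beta_c(S) = \frac{\alpha_c(S) - \alpha_c(S \triangle \{j\})}{2}. \]
By \eqref{eq:alpha-heavy}, $\beta_c(S) = 0$ whenever $|S \cap V_c| > t+1$. For any vector $z = \sum_S z_S e_S$, we obtain
\begin{align*}
\|(\widehat{\Gamma} \odot \Delta_j) z\|^2 &= \sum_c \Big\| \sum_S \beta_c(S)\, z_S\, r_{c,S} \Big\|^2 \\
&\le B \sum_S z_S^2 \sum_c \beta_c(S)^2 && \text{by (C3)} \\
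&\le B \Big( \frac{m}{2T^2} + 4w \Big) \|z\|^2 && \text{by \eqref{eq:alpha-lip}.}
\end{align*}
Deleting columns cannot increase the norm, so
\begin{equation} \label{eq:denominator}
\|\Gamma \odot \Delta_j\|^2 \le B \Big( \frac{m}{2T^2} + 4w \Big).
\end{equation}

Substituting \eqref{eq:numerator} and \eqref{eq:denominator} into Theorem~\ref{thm:adversary} gives $Q(f) = \Omega\big(B^{-1/2} \min\{T, \sqrt{m/w}\}\big)$. Since $T \ge K/8$, the theorem follows.
\end{proof}

\section{Applications} \label{sec:apps}

\subsection{Read-Many Formulas of Depth Two}
Childs, Kimmel, and Kothari \cite{ckk} evaluate any formula with $n$ variables, $S$ leaves, and $G$ gates using $O(\min\{n, \sqrt{S}, n^{1/2}G^{1/4}\})$ queries. The next corollary shows that restricting to depth two saves at most a subpolynomial factor, in every range of the parameters.

\begin{corollary} \label{cor:formulas}
For all $n, S, G \ge 1$, there is a monotone DNF with at most $n$ variables, $S$ leaves, and $G$ gates whose quantum query complexity is at least
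\[ \min\{n, \sqrt{S}, n^{1/2}G^{1/4}\} \cdot 2^{-O(\ell(n))}. \]
\end{corollary}

\begin{proof}
Let $q$ denote the minimum. Set $\beta = \min\{\sqrt{G}, q\} \ge 1$ and $a = \lfloor q^2/\beta^2 \rfloor \ge 1$. Observe that
\[ q^2/\beta = \max\{q^2/\sqrt{G},\ q\} \le n. \]
Let $W = O(\log(2n))$, with $W \ge 2$, bound the widths of the DNFs $g_b$ of Corollary~\ref{cor:gadgets} for all $b \le n$.

If $\beta < W$, take $\AND_a$. It has $a \le \min\{n, S\}$ leaves and query complexity $\Omega(q/W)$.

Otherwise let $b = \lfloor \beta/W \rfloor \ge 1$, and take $g_b \circ \AND_a$, written as a DNF. It has $ab \le q^2/\beta \le n$ variables, at most $b^2+1 \le G$ gates, and at most $b^2 W a \le q^2 \le S$ leaves. By Theorem~\ref{thm:composition}, its query complexity is at least $b\sqrt{a} \cdot 2^{-O(\ell(n))} \ge q \cdot 2^{-O(\ell(n))}$.
\end{proof}

\subsection{Random DNFs and Approximate Degree}
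The approximate degree $\adeg(f)$ is the smallest degree of a real polynomial that is within $1/3$ of $f$ on all of $\bits^n$. It satisfies $\adeg(f) \le 2Q(f)$ \cite{beals}. Gaps larger than the one below are known for other functions \cite{cheatsheets}. The point here is that an almost quadratic gap already occurs for a typical DNF.

\begin{corollary} \label{cor:random}
Let $n \le m \le n^3$, and let $f$ be the disjunction of $m$ independent uniformly random terms of width $w = \lceil \log m \rceil + 1$. With probability $1-o(1)$,
\[ Q(f) = \min\{n, \sqrt{m}\} \cdot n^{\pm o(1)} \qquad \text{and} \qquad \adeg(f) = O(\sqrt{n \log n}). \]
\end{corollary}

\begin{proof}
The lower bound on $Q(f)$ is Theorem~\ref{thm:dnf}(a). For the upper bound, either read the input or run Grover search over the terms.

Let $Z(x)$ be the number of terms satisfied by $x$. This is a polynomial of degree at most $w$. For fixed $x$, the variable $Z(x)$ is binomial with mean $m2^{-w} \le 1/2$, so $\Pr[Z(x) \ge k] \le 1/k!$. For $k = \lceil 4n/\log n \rceil$ and large $n$, we have $k! \ge 2^{2n}$. Thus $Z(x) < k$ for all $x$, with probability at least $1-2^{-n}$.

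There is a univariate polynomial $p$ of degree $O(\sqrt{k})$ with $|p(0)| \le 1/3$ and $|p(i)-1| \le 1/3$ for all $i \in [k]$ \cite{nisanszegedy}. Then $p(Z(x))$ approximates $f$ and has degree $O(w\sqrt{k}) = O(\sqrt{n\log n})$.
\end{proof}

For these DNFs, neither approximate degree nor the adversary method with nonnegative weights can prove a lower bound above $O(\sqrt{n \log n})$.

\section{Future Directions} \label{sec:future}

\subsection{Sharper and Explicit Bounds}
The loss in Theorem~\ref{thm:main} comes from balancing two requirements on the threshold $t$. A small $t$ makes $K$ small in Lemma~\ref{lem:sparse}. A large $t$ increases either the constant $B$ or the size of the orthogonal arrays. We do not know whether some loss of this kind is necessary.

\begin{problem}
Is there a DNF with $O(n)$ terms and quantum query complexity $\tilde{\Omega}(n^{3/4})$?
\end{problem}

It would also be interesting to make the hard DNFs explicit. The main task is to construct about $n^2$ sets of size $O(\log n)$ that are $(n^{1-o(1)}, t)$-sparse for some $t = o(\log n)$.

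\subsection{Other Complexity Measures}
The upper bound $\tilde{O}(n^{1-2^{-d}})$ for linear-size circuits also holds for approximate degree, where it yields agnostic learning algorithms \cite{bkt}. Corollary~\ref{cor:random} shows that random DNFs are far from making it tight.

\begin{problem}
Does every DNF with $O(n)$ terms have approximate degree $O(n^{3/4-\delta})$, for some constant $\delta>0$?
\end{problem}

Finally, merging gates in Lemma~\ref{lem:merge} can greatly increase the number of wires. Our results therefore do not determine the exponent for depth-$d$ circuits with linearly many wires.

\begin{thebibliography}{99}

\bibitem{cheatsheets}
Scott Aaronson, Shalev Ben-David, and Robin Kothari.
\newblock Separations in query complexity using cheat sheets.
\newblock In {\em STOC}, pages 863--876, 2016.

\bibitem{abrw}
Michael Alekhnovich, Eli Ben-Sasson, Alexander A. Razborov, and Avi Wigderson.
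\newblock Pseudorandom generators in propositional proof complexity.
\newblock {\em SIAM J. Comput.}, 34(1):67--88, 2004.

\bibitem{beals}
Robert Beals, Harry Buhrman, Richard Cleve, Michele Mosca, and Ronald de~Wolf.
\newblock Quantum lower bounds by polynomials.
\newblock {\em J. ACM}, 48(4):778--797, 2001.

\bibitem{beame}
Paul Beame and Widad Machmouchi.
\newblock The quantum query complexity of AC$^0$.
\newblock {\em Quantum Information \& Computation}, 12(7--8):670--676, 2012.

\bibitem{belovsrosmanis}
Aleksandrs Belovs and Ansis Rosmanis.
\newblock On the power of non-adaptive learning graphs.
\newblock {\em Computational Complexity}, 23(2):323--354, 2014.

\bibitem{belovsspalek}
Aleksandrs Belovs and Robert \v{S}palek.
\newblock Adversary lower bound for the $k$-sum problem.
\newblock In {\em ITCS}, pages 323--328, 2013.

\bibitem{bbbv}
Charles H. Bennett, Ethan Bernstein, Gilles Brassard, and Umesh Vazirani.
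\newblock Strengths and weaknesses of quantum computing.
\newblock {\em SIAM J. Comput.}, 26(5):1510--1523, 1997.

\bibitem{bkt}
Mark Bun, Robin Kothari, and Justin Thaler.
\newblock Quantum algorithms and approximating polynomials for composed functions with shared inputs.
\newblock {\em Quantum}, 5:543, 2021. Preliminary version in SODA 2019.

\bibitem{ckk}
Andrew M. Childs, Shelby Kimmel, and Robin Kothari.
\newblock The quantum query complexity of read-many formulas.
\newblock In {\em ESA}, pages 337--348, 2012.

\bibitem{glz}
Amin Shiraz Gilani, Fran\c{c}ois Le~Gall, and Xingyu Zhou.
\newblock Improved quantum query bounds for Boolean matrix product verification.
\newblock arXiv:2609.40180, 2026.

\bibitem{gilanizhou}
Amin Shiraz Gilani and Xingyu Zhou.
\newblock Superlinear quantum query lower bounds for subgraph detection.
\newblock arXiv:2609.40263, 2026.

\bibitem{grover}
Lov K. Grover.
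\newblock A fast quantum mechanical algorithm for database search.
\newblock In {\em STOC}, pages 212--219, 1996.

\bibitem{hls}
Peter H{\o}yer, Troy Lee, and Robert \v{S}palek.
\newblock Negative weights make adversaries stronger.
\newblock In {\em STOC}, pages 526--535, 2007.

\bibitem{nisanszegedy}
Noam Nisan and Mario Szegedy.
\newblock On the degree of Boolean functions as real polynomials.
\newblock {\em Computational Complexity}, 4:301--313, 1994.

\bibitem{razborov}
Alexander A. Razborov.
\newblock A new kind of tradeoffs in propositional proof complexity.
\newblock {\em J. ACM}, 63(2), Article 16, 2016.

\bibitem{reichardt}
Ben W. Reichardt.
\newblock Reflections for quantum query algorithms.
\newblock In {\em SODA}, pages 560--569, 2011.

\bibitem{sherstov}
Alexander A. Sherstov.
\newblock The approximate degree of DNF and CNF formulas.
\newblock In {\em STOC}, 2022. Full version: arXiv:2209.01584.

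\bibitem{spalekszegedy}
Robert \v{S}palek and Mario Szegedy.
\newblock All quantum adversary methods are equivalent.
\newblock {\em Theory of Computing}, 2(1):1--18, 2006.

\bibitem{topkis}
Donald M. Topkis.
\newblock Minimizing a submodular function on a lattice.
\newblock {\em Operations Research}, 26(2):305--321, 1978.

\bibitem{zhang}
Shengyu Zhang.
\newblock On the power of Ambainis lower bounds.
\newblock {\em Theoretical Computer Science}, 339(2--3):241--256, 2005.

\end{thebibliography}

\appendix

\section{Random Set Systems Are Sparse} \label{app:sparse}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
The empty set has no heavy indices. Fix $Y$ with $|Y| = y$, where $1 \le y \le K$. Generate $V_c$ by drawing $w$ elements without replacement. Any $t+1$ specified draws all land in $Y$ with probability at most $(y/n)^{t+1}$. So $c$ is heavy for $Y$ with probability at most
\[ \binom{w}{t+1} \Big(\frac{y}{n}\Big)^{t+1} \le \Big(\frac{ewy}{(t+1)n}\Big)^{t+1} =: \pi_y. \]
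By the choice of $K$, we have $ewy/((t+1)n) \le n^{-5/t}$. Applying this to $t$ of the $t+1$ factors, and using $t \ge 1$ for the last one, gives
\[ \pi_y \le \frac{ewy}{2n} \cdot n^{-5}. \]
The sets $V_c$ are independent. Hence the probability that some $Y$ of size $y$ has at least $y$ heavy indices is at most
\[ \binom{n}{y} \cdot m^y \cdot \pi_y^{\,y} \le \Big(\frac{e n m \pi_y}{y}\Big)^y \le \Big(\frac{e^2 m w}{2n^5}\Big)^y \le \Big(\frac{4}{n}\Big)^y, \]
where we used $m \le n^3$ and $w \le n$. For $n \ge 8$, the sum of these bounds over $y \ge 1$ is at most $8/n$.
\end{proof}

\end{document}
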